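\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\AJ}{AJ}

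\title{The Griffiths group of an odd symmetric power of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over an algebraically closed field of positive characteristic $p\not\equiv 1 \pmod{12}$. We prove that, for every odd $n\geq 3$, the Griffiths group of the motive $\Sym^n h^1(E)$ has infinite rank and is infinite modulo every prime $\ell\neq p$.
\end{abstract}

\maketitle

\section{Introduction}

Recent work of Shnidman and Sweeting \cite{SS} gives infinite-dimensional Griffiths groups for the cubes of many elliptic curves without complex multiplication. It continues the study of cycles on triple products by Bloch \cite{Bl} and by Buhler, Schoen and Top \cite{BST}. Infiniteness modulo $\ell$ was proved for very general triple products by Schoen \cite{S2} and Diaz \cite{D}, and for very general abelian threefolds by Totaro \cite{T}. The cycles in these papers come from curves of genus $3$, and the highest symmetric power of $H^1(E)$ that they reach is the third. In positive characteristic the Tate conjecture predicts cycles for all odd symmetric powers. To our knowledge, no cycle with non-torsion Abel--Jacobi invariant in $\Sym^nH^1(E)$ has been constructed, in any characteristic, when $n\geq 7$ and $E$ has no complex multiplication. We construct such cycles for every odd $n$.

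Let $n=2c-1\geq 3$. The group $G=\{\pm1\}^n\rtimes \mathfrak S_n$ acts on $E^n$ by signed permutation matrices, and we put
\[
e=\sum_{g\in G}\det(g)\,g .
\]
The image of $e$ on $H^*(E^n,\QQ_\ell)$ is $\Sym^nH^1(E,\QQ_\ell)\subset H^n(E^n,\QQ_\ell)$. In particular, $e\,CH^c(E^n)$ consists of homologically trivial cycles. We write $\Griff(\Sym^nE)\subset\Griff^c(E^n)$ for its image modulo algebraic equivalence.

\begin{Thm}\label{main}
Let $\kk$ be an algebraically closed field of characteristic $p>0$, with $p\not\equiv1\pmod{12}$. Let $E/\kk$ be an elliptic curve whose $j$-invariant is transcendental over $\FF_p$. Then, for every odd $n\geq3$, the group $\Griff(\Sym^nE)$ has infinite rank, and
\[
\Griff(\Sym^nE)\otimes\ZZ/\ell
\]
is infinite for every prime $\ell\neq p$.
\end{Thm}

\noindent The rank stays infinite modulo all cycles obtained by correspondences from homologically trivial cycles of smaller codimension (Corollary \ref{new}). So for $n\geq5$ the cycles of the theorem cannot be obtained from Ceresa cycles of genus $3$. We do not settle the cases $p\equiv1\pmod{12}$ and characteristic $0$.

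The proof begins in characteristic $0$, with an elliptic curve $A$ of $j$-invariant $0$ or $1728$. We build a correspondence $\Gamma$ between $A^{n+1}$ and a Kuga--Sato variety $W$ of dimension $n+1$, by writing a section of a line bundle of degree $n+1$ as a twisted sum of three powers. As in Schoen's construction of Hodge cycles \cite{S1}, the cycle exists because a cyclic cover becomes trivial over a linear system. The roots of line bundles that we use resemble those of Fan--Jarvis--Ruan theory \cite{FJR}. A computation at a cusp shows that $\Gamma$ does not kill the holomorphic volume form of $A^{n+1}$. Correspondences with this property are predicted by the Hodge conjecture; see \cite{BDP}.

The congruence on $p$ allows us to choose $A$ with supersingular reduction. Modulo $p$, the middle cohomology of $A^{n+1}$ is then algebraic, and $\Gamma$ carries it to cycles on $W$. (For $n=1$, compare Shioda's points of infinite order on the universal curve of level $4$ when $p\equiv3\pmod 4$ \cite{Sh}.) The method of Bloch and Esnault \cite{BE}, as used in \cite{S2}, \cite{T} and \cite{D}, bounds the divisibility of these cycles. Finally, we pass from one cycle to infinitely many by isogenies, as Nori does in \cite{N}. Nori distinguishes the translates of a cycle by their branch loci. Our cycles are unramified over the moduli space, so we use a compactness argument instead.

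\section{Construction of the main correspondence}

Put $N=n+1=2c\geq4$ and $\FF=\overline{\FF}_p$. Choose $m\in\{3,4\}$ with $p\equiv-1\pmod m$, and set
\[
(m_0,m_1,m_2)=(3,3,3)\ \text{ if } m=3,\qquad (m_0,m_1,m_2)=(4,2,4)\ \text{ if } m=4 .
\]
Let $\cO$ be the strict henselization of $\ZZ_{(p)}$, and fix an embedding $\cO\subset\CC$. Give the variable $S_j$ the weight $m/m_j$, and consider the smooth genus one curve
\[
A:\quad S_0^{m_0}+S_1^{m_1}+S_2^{m_2}=0
\]
over $\cO$, with its regular differential
\[
\eta=S_0^2\,S_1^{1-m_1}\,d(S_2/S_0).
\]
Let $\Sigma$ be the group of cyclic permutations of $\{0,1,2\}$ if $m=3$, and the group generated by the transposition $(0\,2)$ if $m=4$. The finite group
\[
B=\bigl((\mu_{m_0}\times\mu_{m_1}\times\mu_{m_2})\rtimes\Sigma\bigr)/\mu_m
\]
acts on $A$; here $\mu_m$ is the subgroup of weighted scalars. It acts on $\eta$ through a surjective character $\rho:B\to\mu_m$. Hence $A$ has complex multiplication by $\QQ(\mu_m)$. Since $p$ is inert in this field, $A_\FF$ is supersingular.

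\begin{Def}
Let $E$ be an elliptic curve over an $\cO$-scheme, and let $\cN=\cO_E(N\cdot 0)$. A \emph{Fermat datum} on $E$ consists of the following.
\begin{enumerate}
\item A $\Sigma$-torsor on $E$. We denote by $\pi:D\to E$ the associated \'etale cover with fibre $\{0,1,2\}$. The integers $m_j$ define a locally constant function $\delta$ on $D$.
\item A line bundle $L$ on $D$ and an isomorphism $L^{\otimes\delta}\cong\pi^*\cN$.
\end{enumerate}
\end{Def}

\noindent Over a field, $H^0(D,L)$ has dimension $\sum_j N/m_j=N$. There is a polynomial map
\[
\Phi:H^0(D,L)\to H^0(E,\cN),\qquad \Phi(s)=\Tr_\pi(s^{\delta}).
\]
\'Etale locally on $E$, the section $s$ is a triple $(S_0,S_1,S_2)$ and $\Phi(s)=\sum S_j^{m_j}$.

A \emph{frame} at a point $z\in E$ is a point of the $\Sigma$-torsor over $z$, together with generators $l_0,l_1,l_2$ of $L$ at the three points of $\pi^{-1}(z)$ such that $l_0^{m_0}=l_1^{m_1}=l_2^{m_2}$. Frames modulo weighted scalars form a $B$-torsor $\cP\to E$. If $\Phi(s)$ vanishes at $z$ and $s$ does not vanish on all of $\pi^{-1}(z)$, then each point of $\cP_z$ turns the value of $s$ at $z$ into a point of $A$.

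Let $Y$ be the fine moduli scheme over $\cO$ of elliptic curves with a level $m$ structure of fixed Weil pairing. It is the complement of finitely many disjoint sections in $\PP^1_\cO$. Its Picard group is zero, so we may fix a generator of $\cN$ along the zero section of the universal curve. Consider Fermat data equipped with a frame at $0$ for which $l_j^{m_j}$ is this generator. They have no automorphisms. Since $p\nmid m$, they are parametrized by a finite \'etale cover of $Y$.

Let $T$ be a connected component of this cover, and let $f:\cE\to T$ be the universal curve. We set
\[
W=\{(z_1,\dots,z_N)\in\cE\times_T\dots\times_T\cE \ :\ z_1+\dots+z_N=0\}.
\]
The first $n$ coordinates identify $W$ with the $n$-fold fibre power of $\cE$. It is smooth of relative dimension $N$ over $\cO$. At the generic point of $W$, choose a section $u$ of $\cN$ with divisor $(z_1)+\dots+(z_N)$. Let $Z$ be the scheme of solutions of
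\[
\Phi(s)=u
\]
over the function field of $W$.

\begin{Lem}\label{basics}
For a suitable component $T$, the scheme $Z$ is nonempty, finite and \'etale over the function field of $W$, and no solution $s$ vanishes on all of a fibre $\pi^{-1}(z_i)$.
\end{Lem}

\begin{proof}
It suffices to check this on an open subset of $W(\CC)$. We describe such a set in coordinates that will be used again in \S\ref{class}.

Let $r_1,\dots,r_N$ be small nonzero complex numbers, extended periodically to all integer indices. Put $Q=r_1\cdots r_N$, $q=Q^m$ and $E=\CC^\times/q^\ZZ$. Choose $w_i\in\CC^\times$, for $i\in\ZZ$, with
\[
w_i/w_{i+1}=r_i,\qquad w_1\cdots w_N=1 ,
\]
and put $z_i=w_i^m$. Then $z_{i+N}=z_i/q$, and the sum of $z_1,\dots,z_N$ on $E$ is zero. We write $z=w^m$ for the coordinate on $\CC^\times$, and define monomials $b_k(w)$, for $k\in\ZZ$, by
\[
b_0=1,\qquad b_k/b_{k-1}=w/w_k .
\]
They satisfy $b_{k+N}(w/Q)=b_N(w/Q)\,b_k(w)$ and
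\begin{equation}\label{ratio}
\frac{b_h(w_i)}{b_i(w_i)}=
\begin{cases}
r_i^{h-i}\,r_{i+1}^{h-i-1}\cdots r_{h-1}& h>i,\\
1& h=i-1,\ i,\\
r_{h+1}\,r_{h+2}^{2}\cdots r_{i-1}^{i-1-h}& h<i-1 .
\end{cases}
\end{equation}
Up to a scalar, which does not affect the assertions, $u$ is the theta function
\[
u=\prod_{i\geq1}(1-z/z_i)\prod_{i\leq0}(1-z_i/z)=\sum_{k\in\ZZ}u_k\,b_k^m .
\]
Here $u_k$ is a convergent power series in $r_1^m,\dots,r_N^m$ with constant term $(-1)^k$. Since $N$ is even, we have $u(z/q)=b_N(w/Q)^m\,u(z)$, and so $u_{k+N}=u_k$.

The three progressions $j+m_j\ZZ$, for $j=0,1,2$, partition $\ZZ$. Write $\overline k$ for the index $j$ of the progression containing $k$. Fix a primitive $m$-th root of unity $\theta$, and put $\theta_0=\theta_1=1$ and $\theta_2=\theta$. For a sequence $(\xi_k)_{k\in\ZZ}$ with
\begin{equation}\label{period}
\xi_{k+N}=\theta_{\overline k}\,\xi_k ,
\end{equation}
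define
\[
S_j(w)=\sum_{\overline k=j}\xi_k\,b_k(w)^{m/m_j}\qquad(j=0,1,2).
\]
These are exactly the triples of holomorphic functions on $\CC^\times$ that satisfy
\[
S_j(\zeta w)=\zeta^{jm/m_j}S_j(w)\quad(\zeta\in\mu_m),\qquad
S_{\overline{j+N}}(w/Q)=\theta_j\,b_N(w/Q)^{m/m_j}S_j(w).
\]
The two transformation rules commute, and the permutation $j\mapsto\overline{j+N}$ lies in $\Sigma$. They therefore define a Fermat datum on $E$, and $\xi_1,\dots,\xi_N$ are coordinates on its space $H^0(D,L)$. When $r$ varies in a small ball in $(\CC^\times)^N$, we can choose the $w_i$, a level structure and a frame at $0$ holomorphically. This determines a component $T$, and $r_1,\dots,r_N$ are local coordinates on the corresponding $W(\CC)$.

A term of $S_j^{m_j}$ with indices $h_1,\dots,h_{m_j}$ is a constant multiple of $b_k^m$, where $k$ is the mean of the indices. Evaluating at $w_k$ and using \eqref{ratio}, we see that the constant is $\xi_{h_1}\cdots\xi_{h_{m_j}}$ times a monomial in $r$. This monomial is $1$ only when all the indices equal $k$. Hence $\Phi(s)=u$ is a system
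\begin{equation}\label{system}
\xi_k^{m_{\overline k}}+g_k(r,\xi)=u_k(r),\qquad k=1,\dots,N .
\end{equation}
If $\xi_h$ is given the weight $1/m_{\overline h}$, then $g_k$ is a homogeneous polynomial of weight $1$. Its coefficients are holomorphic near $r=0$ and vanish at $r=0$.

Consider a solution, and look at the equation for which $|\xi_k|^{m_{\overline k}}$ is largest. It shows that all solutions stay bounded as $r\to0$. At $r=0$ the solutions are the tuples $\varepsilon$ with
\[
\varepsilon_k^{m_{\overline k}}=(-1)^k ,
\]
and they are simple. By the implicit function theorem, for small $r$ the system has exactly one solution $\xi^\varepsilon(r)$ near each $\varepsilon$, and no others. These solutions are simple and holomorphic in $r$. Finally, \eqref{ratio} shows that $S_{\overline i}(w_i)/b_i(w_i)^{m/m_{\overline i}}$ tends to $\varepsilon_i\neq0$ as $r\to0$.
\end{proof}

We fix the component $T$ found in this proof. Let $\cR\to\cE$ be the $\mu_m$-torsor induced from $\cP$ by $\rho$. It is trivialized along the zero section, so it comes from a homomorphism $\cE[m]\to\mu_m$ and is additive for the group law. Since $\sum z_i=0$ on $W$, the product of the torsors $z_1^*\cR,\dots,z_N^*\cR$ is trivial on $W$. Fix a section of this product. Let $W'\to W$ be its inverse image in $z_1^*\cP\times_W\dots\times_Wz_N^*\cP$. Thus $W'$ is a torsor under the kernel of the character $\rho\boxtimes\dots\boxtimes\rho$ of $B^N$.

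Evaluating $s$ at $z_1,\dots,z_N$ gives a morphism $Z\times_WW'\to A^N$. The main correspondence
\[
\Gamma\in CH^N(W\times_\cO A^N)
\]
is the closure of the push-forward of the cycle $[Z\times_WW']$ to $W\times_\cO A^N$.

\section{The cohomology class of $\Gamma$}\label{class}

In this section we work over $\CC$. Let $\omega=\mathrm{pr}_1^*\eta\wedge\dots\wedge\mathrm{pr}_N^*\eta$ be the volume form of $A^N$. Its pull-back to $Z\times_WW'$ is invariant under the structure group of $W'$. It therefore descends to an $N$-form $\Omega$ on $Z$, and $\Gamma^*\omega=\deg(W'/W)\Tr_{Z/W}\Omega$.

\begin{Prop}\label{key}
$\Tr_{Z/W}\Omega\neq0$.
\end{Prop}

\begin{proof}
We use the coordinates of Lemma \ref{basics}, and extend each $\varepsilon$ to all indices by \eqref{period}. The choice $w=w_i$ gives a frame at $z_i$ that does not depend on $s$. So, up to a root of unity, the trace is $\sum_\varepsilon\Omega^\varepsilon$, where
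\[
\Omega^\varepsilon=\eta_1\wedge\dots\wedge\eta_N
\]
and $\eta_i$ is the pull-back of $\eta$ by $r\mapsto(S_0(w_i):S_1(w_i):S_2(w_i))$ for the solution $\xi^\varepsilon(r)$. By \eqref{ratio}, each $\Omega^\varepsilon$ is holomorphic on a full neighbourhood of $r=0$. We will find a Taylor coefficient of $\Omega^\varepsilon$ that is nonzero and independent of $\varepsilon$. This proves the proposition.

\smallskip
\emph{The case $m=3$.} The form $\eta$ is invariant under cyclic permutations, so
\[
\eta_i=\bigl(S_{\overline{i-1}}/S_{\overline i}\bigr)^2\,d\bigl(S_{\overline{i+1}}/S_{\overline{i-1}}\bigr),
\]
with all functions evaluated at $w_i$. By \eqref{ratio},
\[
S_{\overline{i+1}}/S_{\overline{i-1}}=(\varepsilon_{i-2}\,r_{i-1}+\varepsilon_{i+1}\,r_i)/\varepsilon_{i-1}+O(|r|^2).
\]
Since $N$ is even, the value of $\Omega^\varepsilon$ at $r=0$ is
\[
\prod_{i=1}^N\frac{\varepsilon_{i-1}}{\varepsilon_i^2}\cdot
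\Bigl(\prod_{i=1}^N\varepsilon_{i+1}-\prod_{i=1}^N\varepsilon_{i-2}\Bigr)\,dr_1\wedge\dots\wedge dr_N .
\]
By \eqref{period}, the ratio of the two products in parentheses is $\theta_0\theta_1\theta_2=\theta$. The coefficient is therefore
\[
(\theta-1)\prod_{i=1}^N\frac{\varepsilon_{i-1}\varepsilon_{i-2}}{\varepsilon_i^2}
=(\theta-1)\,\frac{\varepsilon_{-1}\varepsilon_0^2}{\varepsilon_{N-1}\varepsilon_N^2}=1-\theta^{-1}\neq0 .
\]

\smallskip
\emph{The case $m=4$.} From now on $k$ denotes an odd index and $h$ an even one. Put
\[
x_k=r_k,\qquad t_h=r_h^2,\qquad \sigma_h=\varepsilon_{h-1}\varepsilon_{h+1}.
\]
These depend only on the index modulo $N$. By \eqref{ratio}, the system \eqref{system} and the forms $\eta_i$ are holomorphic in the variables $x,t$. Let $(x)$ and $(t)$ be the ideals generated by these two sets of variables, and let $J=(x)+(t)^2$.

Modulo $(x)$, the only cross term in \eqref{system} is the term $2\xi_{h-1}\xi_{h+1}t_h$ that $S_1^2$ contributes to the $h$-th equation. Indeed, by \eqref{ratio} every other cross term is divisible by some $x_k$. Modulo $J$, the system thus reads
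\[
\xi_k^2=-1,\qquad \xi_h^4+2\xi_{h-1}\xi_{h+1}t_h=1 ,
\]
and its solution is
\begin{equation}\label{xi}
\xi_k\equiv\varepsilon_k,\qquad \xi_h\equiv\varepsilon_h\bigl(1-\tfrac12\sigma_ht_h\bigr)\pmod J .
\end{equation}

Define
\[
v_k=\frac{S_{\overline{k+1}}}{S_{\overline{k-1}}}(w_k),\qquad
v_{k+1}=\frac{S_{\overline{k-1}}}{S_{\overline{k+1}}}(w_{k+1}).
\]
Exchanging $S_0$ and $S_2$ changes the sign of $\eta$. Hence $\eta_i=\pm f_i\,dv_i$, where the signs do not depend on $\varepsilon$ and the $f_i$ are holomorphic with
\[
f_k(0)=\varepsilon_{k-1}^2/\varepsilon_k,\qquad f_{k+1}(0)=\varepsilon_{k+1}^2/\varepsilon_k .
\]
Since $\varepsilon_h^4=1$, $\varepsilon_k^2=-1$ and $\varepsilon_N=\varepsilon_0$, we have $\prod_{i=1}^Nf_i(0)=(-1)^c$. It remains to study $dv_1\wedge\dots\wedge dv_N$.

By \eqref{ratio}, modulo $(x)^2$ we have
\[
v_k\equiv\frac{\xi_{k+1}x_k+\xi_{k-3}\,t_{k-1}x_{k-2}}{\xi_{k-1}},\qquad
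v_{k+1}\equiv\frac{\xi_{k-1}x_k+\xi_{k+3}\,t_{k+1}x_{k+2}}{\xi_{k+1}} .
\]
Put
\[
y_k=\frac{\varepsilon_{k-1}}{\varepsilon_{k+1}}v_k,\qquad
y'_k=\frac{\varepsilon_{k+1}}{\varepsilon_{k-1}}v_{k+1}-y_k ,
\]
so that $dv_k\wedge dv_{k+1}=dy_k\wedge dy'_k$. The linear part of $y_k$ is $x_k$. Substituting \eqref{xi} gives
\[
y'_k\equiv t_{k+1}P_k-t_{k-1}P'_k\pmod{(x)J},
\]
where
\[
P_k=\sigma_{k+1}x_k+\frac{\varepsilon_{k+3}}{\varepsilon_{k-1}}\,x_{k+2},\qquad
P'_k=\sigma_{k-1}x_k+\frac{\varepsilon_{k-3}}{\varepsilon_{k+1}}\,x_{k-2}.
\]

In the Jacobian matrix of $(y,y')$ with respect to $(x,t)$, the block $\partial y/\partial x$ is the identity at the origin, and the other three blocks vanish there. So the part of degree $c$ of the Jacobian determinant is the determinant of the linear part of $\partial y'/\partial t$. This linear part is a cyclic bidiagonal matrix, with determinant
\[
\prod_kP_k-\prod_kP'_k\qquad(k=1,3,\dots,N-1).
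\]
In each product, the monomial $x_1x_3\cdots x_{N-1}$ arises in exactly two ways: by taking the first term of every factor, or the second term of every factor. The two products of $\sigma$'s cancel. By \eqref{period}, what remains is
\[
\prod_k\frac{\varepsilon_{k+3}}{\varepsilon_{k-1}}-\prod_k\frac{\varepsilon_{k-3}}{\varepsilon_{k+1}}
=\theta_0\theta_2-(\theta_0\theta_2)^{-1}=\theta-\theta^{-1}.
\]
This is nonzero and independent of $\varepsilon$.
\end{proof}

Fix a prime $\ell\neq p$ and put $\cV=\Sym^nR^1f_*\QQ_\ell$. On each geometric fibre over $\cO$, the Leray spectral sequence gives $eH^N(W,\QQ_\ell)=H^1(T,\cV)$.

\begin{Cor}\label{char0}
The map $e\circ\Gamma^*:H^N(A^N_\CC,\QQ_\ell)\to H^1(T_\CC,\cV)$ is nonzero.
\end{Cor}

\begin{proof}
We may use Betti cohomology with complex coefficients. Take the closure of $\Gamma$ over a smooth compactification of $W_\CC$. This shows that $\Gamma^*\omega$ extends to a holomorphic form on the compactification. It is nonzero by Proposition \ref{key}, so by Hodge theory its class in $H^N(W_\CC,\CC)$ is nonzero. A holomorphic $N$-form on $W_\CC$ is locally the product of a $1$-form on $T_\CC$ and a relative volume form. Hence $e$ multiplies it by $|G|$.
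\end{proof}

\section{Nontriviality of the cycle in characteristic $p$}

\begin{Prop}\label{charp}
There is a cycle $\gamma\in CH^c(W_\FF)$ such that $e\gamma$ has nonzero class in $H^1(T_\FF,\cV(c))$.
\end{Prop}

\begin{proof}
The scheme $W\times_\cO A^N$ is smooth and proper over $Y$, and $Y$ is the complement of disjoint sections in $\PP^1_\cO$. A lisse sheaf on $Y$ is tamely ramified along these sections, because their generic points have characteristic $0$. Hence its cohomology on $Y$ maps isomorphically to its cohomology on each geometric fibre \cite[4.7.1]{K}. By the Leray spectral sequence, the same holds for the cohomology of $W\times_\cO A^N$, of $W$ and of $A^N$.

These isomorphisms commute with $G$ and identify the class of $\Gamma_\CC$ with the class of its specialization $\Gamma_\FF$. By Corollary \ref{char0}, the map
\[
e\circ\Gamma_\FF^*:H^{2c}(A^N_\FF,\QQ_\ell(c))\to H^1(T_\FF,\cV(c))
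\]
is nonzero. Since $A_\FF$ is supersingular, $H^2(A^N_\FF,\QQ_\ell(1))$ is spanned by divisor classes. The source of the map is therefore spanned by products of $c$ divisor classes. We take $\gamma=\Gamma_\FF^*\beta$ for a suitable such product $\beta$.
\end{proof}

Let $K$ be the function field of a component of $T_\FF$ on which this class is nonzero. Let $E/K$ be the generic fibre of $\cE$; its $j$-invariant is transcendental over $\FF$. From now on we take $\kk=\overline K$ and $X=E^n$. For a finite extension $K'$ of $K$ we write $G_{K'}=\Aut(\kk/K')$. Put
\[
H=H^n(X_\kk,\ZZ_\ell(c)),\qquad V=e(H\otimes\QQ)=\Sym^nH^1(E_\kk,\QQ_\ell)(c),\qquad\Lambda=H\cap V .
\]
By Igusa's theorem \cite{I}, $G_K$ acts on $H^1(E_\kk,\ZZ_\ell)$ through an open subgroup of $SL_2(\ZZ_\ell)$. So $V$ is absolutely irreducible under every $G_{K'}$.

For $z\in CH^c(X_{K'})$, the cycle $ez$ is homologically trivial and has an $\ell$-adic Abel--Jacobi invariant $\AJ(ez)\in H^1(G_{K'},H)$. We set
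\[
\alpha(z)=e\AJ(ez)\in H^1(G_{K'},\Lambda).
\]
Passing to the limit over $K'$ gives a homomorphism
\[
\alpha:CH^c(X_\kk)\to\cH:=\varinjlim_{K'}H^1(G_{K'},V).
\]
The transition maps are injective, by restriction and corestriction.

\begin{Lem}\label{div}
There is an integer $\nu\geq0$ with the following property. If $z\in CH^c(X_{K'})$ and $ez$ is divisible by $\ell^a$ in $CH^c(X_\kk)$, then $\ell^\nu\alpha(z)$ maps to zero in $H^1(G_{K'},\Lambda/\ell^a)$.
\end{Lem}

\begin{proof}
As cycles on $X_\kk$, write $ez=\ell^az'+\sum_i\operatorname{div}(\varphi_i)$, where the $\varphi_i$ are rational functions on distinct subvarieties of codimension $c-1$. Let $X_1$ be the union of these subvarieties and their conjugates over $K'$. Choose a $G_{K'}$-stable closed subset $X_2$ of pure codimension $c$ that contains the supports of $ez$ and $z'$, the singular locus of $X_1$, and the zeros and poles of the $\varphi_i$. Then the $\varphi_i$, extended by $1$ on the other components, define a unit on $X_1\setminus X_2$.

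The Gysin image of its Kummer class is an element $b$ of the middle term of the exact sequence
\[
0\to H/\ell^a\to H^n(X_\kk\setminus X_2,\ZZ/\ell^a(c))\to H^{2c}_{X_2}(X_\kk,\ZZ/\ell^a(c)).
\]
Up to sign, $b$ maps to the class of $ez$. So $\AJ(ez)$ modulo $\ell^a$ is represented, up to sign, by the cocycle $g\mapsto gb-b$. The class $b$ and its conjugates vanish outside $X_1\cup X_2$, which is a proper closed subset because $c\geq2$. The cocycle therefore takes its values in
\[
M_a=\ker\bigl(H/\ell^a\to H^n(\kk(X),\ZZ/\ell^a(c))\bigr).
\]
The operator $e$ preserves $M_a$. Hence $\alpha(z)$ modulo $\ell^a$ is represented by a cocycle with values in $M_a\cap(\Lambda/\ell^a)$. By Proposition \ref{coniveau} in the Appendix, this group is killed by a power $\ell^\nu$ that does not depend on $a$.
\end{proof}

\begin{Cor}\label{nontrivial}
The class $\alpha(z)\in\cH$ depends only on the class of $ez$ in $\Griff(\Sym^nE)$. Moreover $\alpha(\gamma)\neq0$. In particular, $e\gamma$ has infinite order modulo algebraic equivalence.
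\end{Cor}

\begin{proof}
The groups $H^0(G_{K'},\Lambda/\ell^a)$ are finite, so
\begin{equation}\label{limit}
H^1(G_{K'},\Lambda)=\varprojlim_aH^1(G_{K'},\Lambda/\ell^a).
\end{equation}
Algebraically trivial cycles on $X_\kk$ form a divisible group. The first statement thus follows from Lemma \ref{div}.

For a lisse sheaf on a smooth connected curve, restriction to the generic point is injective on $H^1$. The restriction of the class of $e\gamma$ to the generic point is its Abel--Jacobi invariant \cite[\S9]{J}. So $\alpha(\gamma)\neq0$ by Proposition \ref{charp}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Cycle groups modulo algebraic equivalence do not change under extensions of algebraically closed fields. We may therefore assume that $\kk$ is an algebraic closure of $\FF_p(j(E))$. Up to an isomorphism of fields, $(\kk,E)$ is then the pair of the previous section.

\begin{Prop}\label{infinite}
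The $\QQ_\ell$-span $\cA\subset\cH$ of the image of $\alpha$ is infinite-dimensional.
\end{Prop}

\begin{proof}
Let $\cG$ be the group of pairs $(\tau,\psi)$, where $\tau\in\Aut(\kk/\FF)$ and $\psi:E_\kk\to\tau E_\kk$ is an isogeny of $\ell$-power degree divided by a power of $\ell$. It acts on $H^1(E_\kk,\QQ_\ell)$ by $\psi^*\circ\tau$, and hence on $V$. The stabilizer $\cG_0$ of the lattice $H^1(E_\kk,\ZZ_\ell)$ consists of the pairs for which $\psi$ is an isomorphism. It is a profinite group, an extension of $\Aut(\kk/\FF(j(E)))$ by $\{\pm1\}$, and it contains $G_K$ as an open subgroup. Conjugation by an element of $\cG$ identifies two open subgroups of $\cG_0$, so $\cG$ acts on $\cH$.

Let $C\subset E_\kk$ be a cyclic subgroup of order $\ell^a$. Then $\kk$ is also an algebraic closure of $\FF(j(E_\kk/C))$, so some $\tau$ satisfies $\tau E_\kk\cong E_\kk/C$. The quotient map then gives an element of $\cG$ with elementary divisors $1,\ell^a$ on $H^1(E_\kk,\ZZ_\ell)$. Letting $a$ grow, we see that
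\begin{equation}\label{unbounded}
\text{the image of $\cG$ in $PGL(V)$ is unbounded.}
\end{equation}

Suppose that $\cA$ is finite-dimensional. It is nonzero by Corollary \ref{nontrivial}. If $\psi$ is an isogeny, then $(\tau,\psi)$ sends $\alpha(z)$ to $\alpha((\psi^{\times n})^*\tau z)$. Powers of $\ell$ act on $\cH$ by scalars. So $\cA$ is stable under $\cG$.

Let $U\subset\cG_0$ be the kernel of the action on $\cA$. It is open, and $\cA\subset\cH^U=H^1(U,V)$. Let $\Pi$ be the subgroup of $\cG$ that acts trivially on both $\cA$ and $H^1(E_\kk,\QQ_\ell)$. Then $\Pi$ is normal in $\cG$. It is also a closed subgroup of $U$, and so it is compact.

The quotient $U/\Pi$ is an open subgroup of $SL_2(\ZZ_\ell)$. By Lazard's comparison with Lie algebra cohomology \cite[V.2.4.10]{L} and Whitehead's lemma, $H^1(U/\Pi,V)=0$. Restriction to $\Pi$ therefore embeds $\cA$ in the space of continuous homomorphisms $\Pi\to V$. This embedding is $\cG$-equivariant, because such a homomorphism is determined by its restriction to any open subgroup. Equivalently, we have a nonzero continuous homomorphism
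\[
\Pi\to\cA^\vee\otimes V
\]
that is equivariant for the conjugation action of $\cG$ on $\Pi$. Its image is a compact $\cG$-stable subgroup, and hence a $\cG$-stable lattice in its span.

The group $U$ acts trivially on $\cA^\vee$ and absolutely irreducibly on $V$. So this span equals $\cA'\otimes V$ for a nonzero $\cG$-stable subspace $\cA'\subset\cA^\vee$. Thus $\cG$ has bounded image in $GL(\cA'\otimes V)$. For the operator norms attached to lattices, $\|g'\otimes g\|=\|g'\|\,\|g\|$ and $\|g'\|\,\|g'^{-1}\|\geq1$. It follows that $\|g\|\,\|g^{-1}\|$ is bounded as $g$ runs through the image of $\cG$ in $GL(V)$. This contradicts \eqref{unbounded}.
\end{proof}

By Corollary \ref{nontrivial} and Proposition \ref{infinite}, $\Griff(\Sym^nE)$ has infinite rank.

Suppose that $\Griff(\Sym^nE)\otimes\ZZ/\ell$ is generated by the classes of finitely many cycles $e\gamma_1,\dots,e\gamma_b$. Let $z\in CH^c(X_\kk)$, and choose a finite extension $K'$ of $K$ over which $z$ and all the $\gamma_i$ are defined. The same classes generate $\Griff(\Sym^nE)\otimes\ZZ/\ell^a$ for every $a$, and algebraically trivial cycles are divisible. So for each $a$ there are integers $\lambda_{i,a}$ such that $e(z-\sum_i\lambda_{i,a}\gamma_i)$ is divisible by $\ell^a$ in $CH^c(X_\kk)$. By Lemma \ref{div},
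\[
\ell^\nu\Bigl(\alpha(z)-\sum_i\lambda_{i,a}\,\alpha(\gamma_i)\Bigr)=0\quad\text{in } H^1(G_{K'},\Lambda/\ell^a).
\]
Pass to a subsequence on which each $\lambda_{i,a}$ converges in $\ZZ_\ell$. By \eqref{limit}, $\alpha(z)$ lies in the $\QQ_\ell$-span of $\alpha(\gamma_1),\dots,\alpha(\gamma_b)$. Since $z$ was arbitrary, this contradicts Proposition \ref{infinite}. Theorem \ref{main} is proved. \qed

\begin{Cor}\label{new}
In Theorem \ref{main}, let $\kk$ be an algebraic closure of $\FF_p(j(E))$. Let $I\subset\Griff^c(E^n)$ be the subgroup generated by all classes $\Theta_*y$, where $y$ is a homologically trivial cycle of codimension $c'<c$ on a smooth projective variety $X'/\kk$ and $\Theta$ is a correspondence from $X'$ to $E^n$. Then the image of $\Griff(\Sym^nE)$ in $\Griff^c(E^n)/I$ has infinite rank.
\end{Cor}

\begin{proof}
Since $\alpha(ez)=|G|\,\alpha(z)$, it suffices by Proposition \ref{infinite} to show that $\alpha(\Theta_*y)=0$. By functoriality of the Abel--Jacobi map, it is enough to show that
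\[
e\circ\Theta_*:H^{2c'-1}(X',\QQ_\ell)(c'-c)\to\Sym^nH^1(E,\QQ_\ell)
\]
is zero. If it is not, then it is surjective, because the target is irreducible under every open subgroup of $G_K$. Specialize $X'$, $\Theta$ and $E$ to a finite field $\FF_q$ at a point where they have good reduction and $E$ is ordinary. The Frobenius eigenvalues on the source are algebraic integers divisible by $q$. The target has an eigenvalue that is a unit at a prime above $p$. This is a contradiction.
\end{proof}

\section{Appendix}

We keep the notation of Lemma \ref{div}, and identify $\ZZ_\ell(1)$ with $\ZZ_\ell$ over $\FF$. The first half of the following proof is Gabber's degeneration argument from the appendix to \cite{CT}.

\begin{Prop}\label{coniveau}
There is an integer $\nu$ such that $\ell^\nu$ kills $M_a\cap(\Lambda/\ell^a)$ for every $a\geq1$.
\end{Prop}

\begin{proof}
Choose an absolute value on $\kk$ with $|j(E)|>1$. Over the completion $\widehat\kk$, the curve $E$ is a Tate curve $\mathbb G_m/q^\ZZ$. Choose compatible roots $q^{1/\ell^a}$. The maps
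\[
\mathbb G_m/(q^{1/\ell^a})^\ZZ\to\mathbb G_m/q^\ZZ,\qquad w\mapsto w^{\ell^a},
\]
are $\mu_{\ell^a}$-torsors, and they define a class $\chi\in H^1(E_\kk,\ZZ_\ell)$. Put $v=\chi^{\otimes n}\in\Lambda$.

Let $\mathcal K$ be the completion of $\widehat\kk(w_1,\dots,w_n)$ for the Gauss norm. The uniformization embeds $\kk(X)$ in $\mathcal K$, and it sends $v$ to the symbol $\{w_1,\dots,w_n\}\in H^n(\mathcal K,\ZZ/\ell^a)$. The value group of $\mathcal K$ is divisible, so its inertia group is a pro-$p$ group. Hence its cohomology with coefficients in $\ZZ/\ell^a$ equals that of its residue field $\FF(w_1,\dots,w_n)$. There the symbol has order exactly $\ell^a$, as one sees by taking $n$ successive residues. Consequently,
\begin{equation}\label{order}
\ell^iv\in M_a\quad\Longrightarrow\quad i\geq a .
\end{equation}

Since $V$ is absolutely irreducible, the $\ZZ_\ell$-algebra generated by $G_K$ in $\End(\Lambda)$ contains $\ell^\nu\End(\Lambda)$ for some $\nu$. Let $x\in M_a\cap(\Lambda/\ell^a)$ have order $\ell^h>1$. Write $x=\ell^{a-h}x'$ with $x'\in\Lambda$ primitive. Some endomorphism of $\Lambda$ sends $x'$ to $v$, and $M_a$ is stable under $G_K$. Hence $\ell^{\nu+a-h}v\in M_a$. By \eqref{order}, $h\leq\nu$.
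\end{proof}

\end{document}
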